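# Two Matroids Are Harder Than One: Lower Bounds for Streaming and Offline Submodular Maximization

Claude

*Autonomous unpublished manuscript*

**Abstract.** A monotone submodular function can be maximized over one matroid within a factor $1-1/e$ in polynomial time, and within $1-1/e-\epsilon$ in $O(1/\epsilon)$ passes over a stream. We show that neither guarantee extends to the intersection of two matroids, even two partition matroids. A streaming algorithm that makes polynomially many value queries cannot reach the ratio $0.57$ unless the product of its passes and its memory is nearly linear in the stream length $n$. Offline, an algorithm that makes $n^C$ value queries has ratio at most $1-1/e-1/(160C)$. Hence no polynomial-time algorithm attains $1-1/e$, and attaining $1-1/e-\epsilon$ takes $n^{\Omega(1/\epsilon)}$ queries. For three matroids, the ratio $0.622$ requires $2^{n^{\Omega(1)}}$ queries. All the bounds are unconditional and hold for randomized algorithms.

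## 1 Introduction

A set function $f:2^{\mathcal N}\to\mathbb R_{\ge0}$ is *submodular* if the marginal value $f(S+e)-f(S)$ of an element $e$ never increases as $S$ grows. It is *monotone* if all marginal values are nonnegative. Maximizing such a function over a family of feasible sets is a basic problem in combinatorial optimization, with uses in summarization, allocation and influence maximization.

When the feasible sets form one matroid, the monotone problem is well understood. The ratio $1-1/e$ is achievable in polynomial time [CCPV11], and no better constant is [NW78, Fei98]. Up to an arbitrarily small loss, the same ratio can be reached with nearly linearly many queries when the rank is small [BV14], in a constant number of MapReduce rounds [BENW16], and in a constant number of streaming passes [FLNSZ22, HMM26].

The picture changes once an element takes part in two constraints. Chekuri, Gupta and Quanrud [CGQ15] gave streaming algorithms for matchings, matroid intersections and their common generalization, $p$-matchoids. In their table of offline and streaming ratios, the entry $1-1/e$ appears only for a single matroid. For two matroids, local search gives $1/2-\epsilon$ offline [LSV10] and $1/3-\epsilon$ in multiple passes [CK15, HTW20]. Strong lower bounds are known for a single pass. For offline and multi-pass algorithms, to our knowledge, the only hardness known was the $1-1/e$ inherited from a cardinality constraint. It was therefore possible that the second matroid costs nothing, and that enough time or enough passes would recover $1-1/e$. We rule this out.

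The input is a ground set $\mathcal N$ of $n$ elements, an explicitly given constraint whose largest feasible set has size $k$, and a value oracle for $f$. We count three resources: value queries, elements held in memory, and passes. Other computation and other stored information are free.

| constraint | offline algorithm | multi-pass algorithm | earlier hardness | offline hardness (⋆) | multi-pass hardness (⋆) |
|---|---|---|---|---|---|
| one matroid | $1-1/e$ [CCPV11] | $1-1/e-\epsilon$ [FLNSZ22] | $1-1/e$ | – | – |
| two matroids | $1/2-\epsilon$ [LSV10] | $1/3-\epsilon$ [CK15] | $1-1/e$ | $1-\frac1e-\frac1{160C}$ with $n^C$ queries | $0.57$ |
| three matroids | $1/3-\epsilon$ [LSV10] | $1/4-\epsilon$ [CK15] | $1-1/e$ | $0.622$ | $0.57$ |

*Table 1: Monotone submodular maximization with polynomially many value queries. The algorithms are listed for reference. Columns marked (⋆) are new.*

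**Our results.** We prove three lower bounds. Each uses only partition matroids, so each also applies to $p$-matchoids.

- *Streaming* (Theorem 9). For two matroids, an algorithm with $R$ passes, memory $s$ and $2^{o(k)}$ queries cannot reach the ratio $0.57$ if $Rs=o(n/k^2)$. The order of the stream may be random. The same ratio is out of reach in MapReduce, and for offline algorithms with $o(n^2/k^4)$ queries.
- *Offline, two matroids* (Theorem 10). Every algorithm with polynomially many queries has a ratio strictly below $1-1/e$. More precisely, $n^C$ queries give at most $1-1/e-1/(160C)$. In particular, no $(1-1/e-\epsilon)$-approximation runs in time $g(\epsilon)\,\mathrm{poly}(n)$, for any function $g$.
- *Offline, three matroids* (Theorem 12). The ratio $0.622$ requires $2^{n^{\Omega(1)}}$ queries.

Two things are not proved here. First, the offline gap for two matroids shrinks as the exponent $C$ grows, so a $(1-1/e-\epsilon)$-approximation with $n^{g(\epsilon)}$ queries may still exist. On the class of constraints we use, it does exist, and our exponent $1/\epsilon$ is tight (Proposition 13). Second, our two-matroid instances are matching problems in bipartite *multigraphs*, and the parallel edges are essential to the proof. We make no claim about simple graphs.

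**A brief overview of techniques.** Under one matroid, a fractional solution can be rounded at least as well as if its elements were sampled independently. Two matroids can force choices to be positively correlated. The edges of a cycle of length $2L$ fall into two *sides*, its two perfect matchings. A matching either stays on one side or has at most $L-1$ edges. We let the edges of a side overlap in value. An algorithm must then either accept this overlap or give up an edge.

This alone is not an obstacle, since the optimum is also a matching. We therefore replace each edge by many parallel copies. On one hidden side of each cycle we hide $L$ special copies that hardly overlap with each other. They behave exactly like ordinary copies in any typical query that contains at most $C$ of them. Finding $C+1$ at once takes about $n^{C+1}$ queries. For $C=1$, it takes nearly as much work in a stream as bringing every pair of elements into memory together.

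It remains to combine many cycles so that this local loss comes on top of the usual loss of $1/e$. The objective that does so has a coverage interpretation. Every side has its own universe, and an ordinary edge covers a random $1/(KL)$ fraction of it. The special edges together cover a *target* that fills a $1/K$ fraction of the hidden side's universe. An item consists of one random point from the targets and $2K-1$ random points from the rest, and it counts as covered if any of its points is. The special edges cover almost every item. A set chosen without knowing the hidden sides covers only a $1-Z^{2K}$ fraction, where $Z$ is the uncovered fraction of all the universes. The parameter $K$ weakens the overlap, which makes it affordable to hide $C$ special edges at a time.

The use of a symmetric region to hide the optimum is the symmetry gap method of [FMV11, Von13], and it goes back to [NW78]. The explicit splicing and truncation that we use to create this region follow the style of Li, Liu and Vondrák [LLV20]. Hiding one useful element among many look-alikes is also the basis of the one-pass bound in [FNSZ23]. What is new is the use of the second matroid to force overlap, and the two-level objective that turns it into a loss beyond $1/e$.

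**Related work.** Greedy gives $1/(p+1)$ for $p$ matroids [FNW78]. Local search gives $1/p-\epsilon$ for $p\ge2$ matroids [LSV10] and for $p$-exchange systems [FNSW11]. Dependent rounding for matchings and matroid intersection is studied in [CVZ11]. A recent preprint obtains $1-1/e-\epsilon$ for matroid intersections in fixed-parameter time [FPT26], which is consistent with our bounds because our ranks grow with $n$. For large $p$, hardness far below $1-1/e$ follows from $p$-dimensional matching [HSS06, LST25]. Those bounds do not go below $1-1/e$ at $p=2$ or $p=3$.

In one pass, the optimal ratio for a single matroid lies between $0.3178$ [FLNSZ22] and $0.31857$ [HMM26]. For submodular matching, one-pass lower bounds appear in [LW21, FNSZ22, HMY26], and the last of these excludes ratios above $1/3$. None of them applies to many passes, where $1/3-\epsilon$ is achievable. For one matroid, $\Theta(1/\epsilon)$ passes are necessary and sufficient to reach $1-1/e-\epsilon$ with small memory [HMM26]. For two matroids, we show that even $n^{1-o(1)}$ passes leave a constant gap.

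**Paper organization.** Section 2 fixes the models and proves two analytic lemmas. Section 3 constructs the hard instances and gives a general bound for them. Section 4 applies this bound to streams, and Section 5 to offline algorithms.

## 2 Preliminaries

**Matroids and matchoids.** We need only *partition matroids*. The ground set is split into blocks, and a set is independent if it has at most one element in each block. We also allow *loops*, which belong to no independent set. A set is *feasible* for $p$ matroids if it is independent in all of them. Such a constraint is a special case of a $p$-matchoid. For two partition matroids, view the blocks as vertices and the elements as edges. The feasible sets are then the matchings of a bipartite multigraph.

**Models.** An algorithm may be randomized and must output a feasible set. It has *ratio* $\alpha$ if its output $S$ satisfies $\mathbb E[f(S)]\ge\alpha\,\mathrm{OPT}$ on every instance.

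A *streaming algorithm with memory $s$* holds at most $s$ elements at a time, including the one that has just arrived. It may query any subset of the elements it holds, feasible or not. The order in each pass may be any order, fixed or random, that does not depend on $f$.

In each round of a *MapReduce algorithm*, each of $M$ machines receives at most $s$ elements and adaptively queries subsets of them. The initial distribution of elements does not depend on $f$. Communication between rounds is unrestricted.

**Residual functions.** Call $G:2^{\mathcal N}\to[0,1]$ *residual* if $1-G$ is monotone and submodular. Equivalently, the decrement $G(S)-G(S+e)$ is nonnegative and does not increase as $S$ grows. A weighted average of residual functions is residual.

**Lemma 1.** *Let $\Psi:[0,1]^2\to[0,1]$ be continuously differentiable. Suppose its partial derivatives are nonnegative and nondecreasing in both variables. If $U$ and $W$ are residual, then so is $\Psi(U,W)$.*

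*Proof.* Let $S\subseteq S'$ and $e\notin S'$. Put $x=(U(S),W(S))$ and $x'=(U(S'),W(S'))$. Let $d$ and $d'$ be the vectors by which these points decrease when $e$ is added. Coordinatewise, $x\ge x'$ and $d\ge d'\ge0$. Hence
$$\Psi(x)-\Psi(x-d)\ \ge\ \Psi(x)-\Psi(x-d')\ \ge\ \Psi(x')-\Psi(x'-d')\ \ge\ 0 .$$
The first and last inequalities hold because $\Psi$ is nondecreasing. The middle one holds because $\nabla\Psi$ is nondecreasing. ∎

The next lemma gives a function that resembles $uw^{D-1}$, but depends only on a weighted mean of $u$ and $w$ when the two are close.

**Lemma 2.** *Let $D\ge2$ be an integer and $0<\xi\le1/4$. Write $\mu(u,w)=(u+(D-1)w)/D$. There is a function $\Psi$ satisfying the hypotheses of Lemma 1 such that*

1. *$\Psi(u,w)=\mu(u,w)^D$ whenever $u\ge(1-\xi)w$;*
2. *$\Psi(u,w)\le\mu(u,w)^D$ everywhere;*
3. *$\Psi(u,1)\le u+\xi$.*

*Proof.* Let $\beta=1-\xi/D$, and define
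$$\Psi(u,w)=\begin{cases}\mu(u,w)^D & \text{if } u\ge(1-\xi)w,\\[2pt] (\beta w)^{D-1}\big(u+\xi(1-1/D)\,w\big) & \text{if } u\le(1-\xi)w.\end{cases}$$
On the ray $u=(1-\xi)w$, both expressions have value $(\beta w)^D$ and gradient $(\beta w)^{D-1}\cdot(1,D-1)$. So $\Psi$ is continuously differentiable. Both expressions are polynomials with nonnegative coefficients. The partial derivatives are therefore nonnegative and nondecreasing on each piece, and by continuity on the whole square.

Property 1 holds by definition. For fixed $w$, the second expression is a tangent line to the convex function $u\mapsto\mu(u,w)^D$. This gives property 2, and shows that $\Psi\le1$. Property 3 follows from the second expression when $u\le1-\xi$, and from $\Psi\le1$ otherwise. ∎

## 3 The Hard Instances

**Outline of the analysis.** We define a constraint, a random objective $f$ with a hidden feasible set $O$, and a fixed objective $\bar f$ that does not depend on $O$. We first show that $f(O)$ is close to $1$, while $\bar f$ is small on every feasible set. We then show that $f$ and $\bar f$ agree on a set unless it contains more than $C$ elements of $O$ or is unusually correlated with the hidden sides. An algorithm with limited resources is unlikely to find such a set, so it behaves as if the objective were $\bar f$.

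**Some notation for the analysis.**

- The *gadget* $\Gamma$ is a bipartite graph with sides $A_0$ and $A_1$ of size $L\ge2$. It is the union of $p$ perfect matchings $\Gamma_1,\dots,\Gamma_p$.
- $m$ is the number of copies of the gadget, and $q$ is the number of *labels*. We put $k=Lm$.
- $K\ge1$ and $1\le C\le L$ are integers, and $0<\xi\le1/4$.
- $r=1-1/(KL)$, and $\Psi$ is the function of Lemma 2 for $D=2K$.
- The gadget enters the final bound only through
$$z=\min\Big\{\tfrac12\big(r^{|I\cap A_0|}+r^{|I\cap A_1|}\big)\ :\ I \text{ is an independent set of vertices in }\Gamma\Big\}.$$

### 3.1 The constraint

The ground set is $[m]\times(A_0\cup A_1)\times[q]$. For $c\in[p]$, the $c$-th partition matroid has one block $\{g\}\times\{u,v\}\times[q]$ for each $g\in[m]$ and each edge $uv\in\Gamma_c$.

A set is feasible exactly when, in each copy $g$, it uses at most one label per vertex and the vertices it uses are independent in $\Gamma$. The largest feasible sets have size $k$. When $\Gamma$ is a cycle, the feasible sets are the matchings in $m$ disjoint cycles of length $2L$ whose edges have multiplicity $q$.

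To obtain a prescribed ground set size $n\ge2k$, we take $q=\lfloor n/(2k)\rfloor\ge n/(4k)$ and pad with loops that the objective ignores. We disregard these loops from now on.

For $g\in[m]$ and $b\in\{0,1\}$, call $B_{g,b}=\{g\}\times A_b\times[q]$ a *bundle*. Choose a *hidden side* $\sigma_g\in\{0,1\}$ for each $g$, and then a label $\lambda_{g,v}\in[q]$ for each $v\in A_{\sigma_g}$. All these choices are uniform and independent. The hidden set is
$$O=\{(g,v,\lambda_{g,v}) : g\in[m],\ v\in A_{\sigma_g}\},$$
and it is feasible.

### 3.2 The objective

For $0\le i\le L$, let
$$a(i)=1-\frac1L\sum_{t=0}^{i-1}r^{\min(t,\,C-1)} .$$
This is the uncovered fraction of a target after $i$ special elements have been taken.

**Lemma 3.** *The sequence $a$ is nonincreasing and convex, and $a(i)\ge1-i/L\ge0$. Moreover,*
$$a(i)+K-1=Kr^i\quad\text{for } i\le C,\qquad\text{and}\qquad a(L)\le\frac{C-1}{KL}.$$

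*Proof.* The terms of the sum are nonincreasing in $t$ and lie in $[r^{C-1},1]$. This gives the first sentence, and also $a(L)\le1-r^{C-1}\le(C-1)/(KL)$. For $i\le C$ the sum equals $(1-r^i)/(1-r)=KL(1-r^i)$. ∎

For a set $S$ and a copy $g$, let
$$i_g=|S\cap B_{g,\sigma_g}\cap O|,\qquad j_g=|(S\cap B_{g,\sigma_g})\setminus O|,\qquad j'_g=|S\cap B_{g,1-\sigma_g}| .$$
Define
$$U(S)=\frac1m\sum_{g}a(i_g)\,r^{j_g},\qquad W(S)=\frac1m\sum_g\frac{(K-1)\,r^{j_g}+K\,r^{j'_g}}{2K-1},\qquad Z(S)=\frac1{2m}\sum_{g,b}r^{|S\cap B_{g,b}|}.$$
The two objectives are
$$f(S)=\min\Big\{1-\xi,\ \ 1-\Psi\big(U(S),W(S)\big)+\frac{\xi|S|}{k}\Big\},$$
$$\bar f(S)=\min\Big\{1-\xi,\ \ 1-Z(S)^{2K}+\frac{\xi|S|}{k}\Big\}.$$
The function $\bar f$ does not depend on the hidden choices. The term $\xi|S|/k$ makes large queries uninformative.

**Lemma 4.** *Both $f$ and $\bar f$ are nonnegative, monotone and submodular, and both vanish on the empty set.*

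*Proof.* Consider one term $a(i_g)r^{j_g}$ of $U$. Adding an element of $O$ to its bundle decreases it by $(a(i_g)-a(i_g+1))r^{j_g}$. Adding any other element of that bundle decreases it by $(1-r)a(i_g)r^{j_g}$. By Lemma 3, both amounts are nonnegative and nonincreasing in $i_g$ and $j_g$. So $U$ is residual, and in the same way so are $W$ and $Z$.

By Lemma 1, $\Psi(U,W)$ and $Z^{2K}$ are residual. Monotonicity and submodularity are preserved by adding a nonnegative linear function and by taking the minimum with a constant. Finally, $U$, $W$ and $Z$ equal $1$ on the empty set, and $\Psi(1,1)=1$. ∎

**Lemma 5.** *We have $f(O)\ge1-\xi-\frac{C-1}{KL}$. Every feasible set $S$ has $\bar f(S)\le1-z^{2K}+\xi$.*

*Proof.* We have $U(O)=a(L)$, $W(O)=1$ and $|O|=k$. By Lemma 2(3), $f(O)\ge\min\{1-\xi,\ 1-a(L)\}$, and Lemma 3 gives the first claim. If $S$ is feasible, then $|S|\le k$. Also $Z(S)$ is an average of $m$ numbers, one for each copy, and each is at least $z$. ∎

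### 3.3 Relating $f$ to $\bar f$

Let
$$Z_\sigma(S)=\frac1m\sum_g r^{|S\cap B_{g,\sigma_g}|}.$$
Call $S$ *balanced* if $Z_\sigma(S)\ge Z(S)-\xi^2/4$.

**Lemma 6.** *Suppose $m\ge4/\xi^2$. Then $f(S)=\bar f(S)$ if $|S|\ge k/\xi$, and also if $S$ is balanced and $|S\cap O|\le C$.*

*Proof.* If $|S|\ge k/\xi$, both functions equal $1-\xi$. Now assume the second condition, and omit the argument $S$.

Every $i_g$ is at most $C$. By Lemma 3,
$$\frac{U+(2K-1)W}{2K}=\frac1m\sum_g\frac{(a(i_g)+K-1)\,r^{j_g}+K\,r^{j'_g}}{2K}=\frac1{2m}\sum_g\big(r^{i_g+j_g}+r^{j'_g}\big)=Z. \tag{1}$$
If $Z^{2K}\le\xi$, then $\Psi(U,W)\le\xi$ by (1) and Lemma 2(2). Both functions again equal $1-\xi$.

So assume $Z^{2K}>\xi$, which implies $Z>\xi$. Lemma 3 gives $a(i)r^j\ge r^{i+j}-i/L$. Since $\sum_g i_g\le C\le L$,
$$U\ \ge\ Z_\sigma-\frac1m\ \ge\ Z-\frac{\xi^2}{2}\ \ge\ \Big(1-\frac\xi2\Big)Z .$$
We claim that $U\ge(1-\xi)W$. This is clear if $U\ge W$. Otherwise $Z\le W$ by (1), and
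$$W-U=\frac{2K}{2K-1}\,(Z-U)\ \le\ 2(Z-U)\ \le\ \xi Z\ \le\ \xi W .$$
By Lemma 2(1) and (1), $\Psi(U,W)=Z^{2K}$. ∎

### 3.4 Overall analysis

The *probes* of a run are the sets it queries together with the set it outputs. A set of $C+1$ elements is *exposed* if it is contained in a probe of size less than $k/\xi$.

**Lemma 7.** *Suppose that every run of an algorithm on $\bar f$ has at most $T$ probes and exposes at most $P$ sets, where*
$$T\,e^{-m\xi^4/8}+P\,q^{-(C+1)}\le\xi . \tag{2}$$
*Then, for some outcome of the hidden choices, the output $S$ of the algorithm on $f$ satisfies*
$$\mathbb E[f(S)]\le1-z^{2K}+2\xi,\qquad\text{while}\qquad \mathrm{OPT}\ge1-\xi-\frac{C-1}{KL}.$$

*Proof.* Since $T\ge1$, condition (2) implies $m\ge4/\xi^2$. Fix the random bits of the algorithm, and the order of the stream if there is one. Run the algorithm on $\bar f$. The probes of this run do not depend on the hidden choices.

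For a fixed probe $S$, the number $Z_\sigma(S)$ is an average of $m$ independent random variables in $[0,1]$, and its mean is $Z(S)$. By Hoeffding's inequality, $S$ fails to be balanced with probability at most $\exp(-2m(\xi^2/4)^2)=e^{-m\xi^4/8}$.

A fixed set of $C+1$ elements lies in $O$ only if its elements sit at distinct pairs $(g,v)$ and all their labels are the hidden ones. This has probability at most $q^{-(C+1)}$.

By (2), with probability at least $1-\xi$, every probe is balanced and no exposed set lies in $O$. In that event Lemma 6 shows that $f$ and $\bar f$ agree on every probe. By induction on the queries, the run on $f$ is identical to the run on $\bar f$. Its output therefore has value at most $1-z^{2K}+\xi$, by Lemma 5. In the remaining event the output has value at most $1$.

So the expected value, over the hidden choices and the fixed bits, is at most $1-z^{2K}+2\xi$. Some outcome of the hidden choices achieves at most this average. The bound on $\mathrm{OPT}$ is Lemma 5. ∎

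**Remark.** By Lemma 4, $\bar f$ is itself a legal objective. So the resource bounds of an algorithm apply to its runs on $\bar f$, as Lemma 7 requires.

## 4 A Lower Bound for Many Passes

For two matroids we take $\Gamma$ to be a cycle. We use one property of it.

**Lemma 8.** *Let $I$ be an independent set in the cycle of length $2L$. If $I$ meets both sides, then $|I|\le L-1$.*

*Proof.* The set $X=I\cap A_0$ is nonempty. It is not all of $A_0$, since then $I$ could not meet $A_1$. A nonempty proper subset $X$ of one side of an even cycle has at least $|X|+1$ neighbors. Hence $|I\cap A_1|\le L-|X|-1$. ∎

**Theorem 9.** *There is a constant $c>0$ with the following property. Let $k$ be a multiple of $4$ with $1/c\le k\le\sqrt{cn}$. Consider monotone submodular maximization on $n$ elements over two partition matroids whose largest feasible set has size $k$. An algorithm that makes at most $2^{ck}$ value queries has ratio less than $0.57$ in each of the following cases.*

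1. *It is a streaming algorithm with $R$ passes and memory $s$, and $Rs\le cn/k^2$.*
2. *It is a MapReduce algorithm with $R$ rounds and $M$ machines of memory $s$, and $RMs^2\le cn^2/k^2$.*
3. *It makes at most $cn^2/k^4$ value queries.*

*Proof.* Let $\Gamma$ be the cycle of length $8$. Take $L=4$, $K=C=1$, $m=k/4$ and $\xi=10^{-4}$, so that $r=3/4$.

An independent set contained in one side contributes at least $(1+r^4)/2=337/512$ to the minimum defining $z$. By Lemma 8, an independent set meeting both sides contributes at least $(r^2+r)/2=21/32$. Hence $z\ge21/32$, and $1-z^2\le583/1024<0.5694$.

We verify (2). There are at most $2^{ck}+1$ probes. If $c$ is small enough, then $k\ge1/c$ makes the first term of (2) at most $\xi/2$.

Since $C=1$, the exposed sets are pairs. The output exposes at most $k^2\le cn^2/k^2$ of them. We now count the pairs exposed by queries.

- In case 1, two elements can be queried together only if they are in memory together. Each of the $Rn$ arrivals creates at most $s$ new such pairs, for a total of $Rns\le cn^2/k^2$.
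- In case 2, each machine exposes at most $s^2$ pairs per round, for a total of $RMs^2\le cn^2/k^2$.
- In case 3, each query exposes at most $(k/\xi)^2$ pairs, for a total of $c\,\xi^{-2}n^2/k^2$.

In every case $P\le2c\,\xi^{-2}n^2/k^2$. Since $q\ge n/(4k)$, the second term of (2) is at most $32c/\xi^2$. This is at most $\xi/2$ when $c$ is small enough.

By Lemma 7, the ratio is at most $(0.5694+2\xi)/(1-\xi)<0.57$. ∎

**Remark.** With $k=\Theta(\log^2n)$, the theorem allows any polynomial number of queries. It then covers every streaming algorithm with $Rs=o(n/\log^4n)$, and every offline algorithm with $o(n^2/\log^8n)$ queries. In contrast, for one matroid, $O(1/\epsilon)$ passes and $3k+1$ stored elements give $1-1/e-\epsilon$ [HMM26].

## 5 Lower Bounds for Offline Algorithms

### 5.1 Two matroids

To withstand $n^C$ queries, we must hide $C$ special elements at a time. This costs the optimum about $C/(KL)$. An algorithm loses $\Theta(1/K)$ to overlap if it stays on one side of a cycle, and $\Theta(1/L)$ if it mixes the two sides. Taking $K$ and $L$ to be large multiples of $C$ makes both losses exceed the cost to the optimum.

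**Theorem 10.** *Let $C$ be a positive integer, and consider monotone submodular maximization on $n$ elements over two partition matroids. An algorithm has ratio at most*
$$1-\frac1e-\frac1{160\,C}$$
*in each of the following cases.*

1. *$C$ is fixed, $n$ is sufficiently large, and the algorithm makes at most $n^C$ value queries.*
2. *$n$ exceeds an absolute constant, $C\le n^{1/30}$, and the algorithm makes at most $n^{C/2}$ value queries.*

*Proof.* Let $\Gamma$ be the cycle of length $2L$, and take
$$K=8C,\qquad L=4K=32C,\qquad \xi=\frac1{100L},\qquad m=\big\lceil8\xi^{-4}(C+1)\ln n\big\rceil .$$

*Bounding $z$.* We use the inequalities
$$\frac1{KL}\ \le\ \ln\frac1r\ \le\ \frac1{KL-1}.$$
Let $I$ be independent, with $x=|I\cap A_0|$ and $y=|I\cap A_1|$.

Suppose $I$ meets both sides. By Lemma 8 and the inequality of arithmetic and geometric means,
$$\Big(\frac{r^x+r^y}{2}\Big)^{2K}\ \ge\ r^{K(L-1)}\ \ge\ \exp\Big(-1+\frac{K-1}{KL-1}\Big)\ \ge\ \frac1e\Big(1+\frac7{8L}\Big).$$

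Suppose instead that $I$ lies in one side. Then
$$\Big(\frac{r^x+r^y}{2}\Big)^{2K}\ \ge\ \Big(\frac{1+r^L}{2}\Big)^{2K}=\ r^{KL}\cosh^{2K}\Big(\frac L2\ln\frac1r\Big).$$
The first factor is at least $\exp(-1-\frac1{KL-1})\ge\frac1e(1-\frac1{8L-1})$. The second factor is at least $(1+\frac1{8K^2})^{2K}\ge1+\frac1{4K}=1+\frac1L$. Their product is at least $\frac1e(1+\frac6{7L})$.

Since $6/(7e)>0.31$, we conclude that
$$z^{2K}\ \ge\ \frac1e+\frac{0.31}{L}.$$

*Verifying (2).* In both cases $T\le2n^C$, so the first term of (2) is at most $2/n$. Each probe exposes at most $(k/\xi)^{C+1}$ sets, and $q\ge n/(4k)$. The second term is therefore at most
$$T\Big(\frac{4k^2}{\xi n}\Big)^{C+1}. \tag{3}$$
Here $k=O(C^6\log n)$, so the base in (3) is $O(C^{13}\log^2n\,/\,n)$.

In case 1, (3) is $O(\log^{2C+2}n\,/\,n)$ and $\xi$ is a constant, so (2) holds for large $n$. In case 2, the base is at most $n^{-1/2}$ and $T\le2n^{C/2}$, so (3) is at most $2n^{-1/2}$. Since $\xi\ge n^{-1/30}/3200$, condition (2) holds again.

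*The ratio.* We have $2\xi=0.02/L$ and $\xi+\frac{C-1}{KL}\le0.135/L$. By Lemma 7, the ratio is at most
$$\frac{1-1/e-0.29/L}{1-0.135/L}\ \le\ 1-\frac1e-\frac{0.2}{L},$$
where the last step uses $0.2+0.135\,(1-1/e)<0.29$. Finally, $0.2/L=1/(160C)$. ∎

**Corollary 11.** *Let $n$ be sufficiently large and $n^{-1/30}\le\epsilon\le1/400$. A $(1-1/e-\epsilon)$-approximation for two partition matroids requires more than $n^{1/(800\epsilon)}$ value queries. In particular, a $(1-1/e)$-approximation requires $2^{n^{\Omega(1)}}$ value queries.*

*Proof.* Apply case 2 of Theorem 10 with $C=\lfloor1/(200\epsilon)\rfloor$. Then $C\ge1/(400\epsilon)$ and $1/(160C)>\epsilon$. ∎

### 5.2 A constant gap for three matroids

In a long cycle, mixing the two sides costs only one element. With a third matroid the gadget can be an expander, and mixing then costs a constant fraction.

We use the following result of Marcus, Spielman and Srivastava [MSS18]. For every $L\ge2$ there is a union of three perfect matchings between two sets of size $L$ whose biadjacency matrix has second singular value at most $2\sqrt2$.

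**Theorem 12.** *For sufficiently large $n$, an algorithm for monotone submodular maximization over three partition matroids that makes at most $2^{n^{1/10}}$ value queries has ratio less than $0.622$.*

*Proof.* Take
$$K=1,\qquad C=\lfloor n^{1/10}\rfloor,\qquad L=10^5C,\qquad \xi=10^{-5},\qquad m=\big\lceil8\xi^{-4}(C+1)\ln n\big\rceil .$$
Let $\Gamma$ be the graph of [MSS18]. Now $k=O(C^2\log n)$, so the base in (3) is at most $n^{-1/2}$. Also $T\le2n^{C/2}$. Hence (2) holds as in the proof of Theorem 10.

Let $I$ be an independent set with $xL$ vertices in $A_0$ and $yL$ vertices in $A_1$. There are no edges between its two parts. The expander mixing lemma therefore gives
$$3xy\le2\sqrt2\,\sqrt{x(1-x)\,y(1-y)} .$$
So $9xy\le8(1-x)(1-y)$, which is equivalent to $x+y\le1-xy/8$. With $u=x+y$ and $v=x-y$, this reads
$$u-\frac{v^2}{32}\ \le\ 1-\frac{u^2}{32}.$$
Consequently $u-v^2/32\le\min\{u,\ 1-u^2/32\}\le0.971$. Since $|v|\le1$, we have $\cosh^2(v/2)\ge1+v^2/4\ge e^{v^2/32}$. Thus
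$$\Big(\frac{e^{-x}+e^{-y}}2\Big)^2=e^{-u}\cosh^2(v/2)\ \ge\ e^{-0.971}.$$
For $0\le t\le1$ we have $r^{tL}\ge e^{-t}e^{-1/(L-1)}$. It follows that $z^2\ge e^{-0.971}e^{-2/(L-1)}>0.3786$. By Lemma 7, the ratio is at most
$$\frac{0.6214+2\cdot10^{-5}}{1-2\cdot10^{-5}}<0.622 . \qquad ∎$$

### 5.3 The exponent is tight for paths and cycles

Our two-matroid instances are multigraphs whose underlying simple graph has maximum degree two. On this class, the exponent in Corollary 11 is tight up to a constant factor.

**Proposition 13.** *For matchings in a multigraph whose underlying simple graph has maximum degree two, monotone submodular maximization has a $(1-1/e-\epsilon)$-approximation that runs in time $n^{O(1/\epsilon)}$.*

*Proof.* Let $\ell=\lceil1/\epsilon\rceil$. Number the simple edges consecutively along each path and cycle. For $t\in[\ell]$, let $\mathcal N_t$ consist of all parallel copies of the edges whose number is congruent to $t$ modulo $\ell$.

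Let $O^*$ be an optimal matching. By submodularity, $\sum_t\big(f(O^*)-f(O^*\setminus\mathcal N_t)\big)\le f(O^*)$. So for some $t$, deleting $\mathcal N_t$ keeps a $1-\epsilon$ fraction of the optimum. We try every $t$.

After the deletion, each component has fewer than $2\ell$ simple edges, and hence at most $(n+1)^{2\ell}$ matchings. Treat each such matching as a new element, and let the value of a family of them be $f$ of their union. This function is monotone and submodular. Choosing at most one matching from each component is a single partition matroid constraint. The algorithm of [CCPV11] solves this problem within $1-1/e$. ∎

A constant offline gap for two matroids, if there is one, therefore needs constraints with more structure than paths and cycles.

## References

- [BENW16] R. da Ponte Barbosa, A. Ene, H. L. Nguyen, J. Ward. A new framework for distributed submodular maximization. FOCS 2016.
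- [BV14] A. Badanidiyuru, J. Vondrák. Fast algorithms for maximizing submodular functions. SODA 2014.
- [CCPV11] G. Calinescu, C. Chekuri, M. Pál, J. Vondrák. Maximizing a monotone submodular function subject to a matroid constraint. SIAM J. Comput., 2011.
- [CGQ15] C. Chekuri, S. Gupta, K. Quanrud. Streaming algorithms for submodular function maximization. ICALP 2015. arXiv:1504.08024.
- [CK15] A. Chakrabarti, S. Kale. Submodular maximization meets streaming: matchings, matroids, and more. Math. Program., 2015.
- [CVZ11] C. Chekuri, J. Vondrák, R. Zenklusen. Multi-budgeted matchings and matroid intersection via dependent rounding. SODA 2011.
- [Fei98] U. Feige. A threshold of ln n for approximating set cover. J. ACM, 1998.
- [FLNSZ22] M. Feldman, P. Liu, A. Norouzi-Fard, O. Svensson, R. Zenklusen. Streaming submodular maximization under matroid constraints. ICALP 2022. arXiv:2107.07183.
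- [FMV11] U. Feige, V. Mirrokni, J. Vondrák. Maximizing non-monotone submodular functions. SIAM J. Comput., 2011.
- [FNSW11] M. Feldman, J. Naor, R. Schwartz, J. Ward. Improved approximations for k-exchange systems. ESA 2011.
- [FNSZ22] M. Feldman, A. Norouzi-Fard, O. Svensson, R. Zenklusen. Submodular maximization subject to matroid intersection on the fly. ESA 2022.
- [FNSZ23] M. Feldman, A. Norouzi-Fard, O. Svensson, R. Zenklusen. The one-way communication complexity of submodular maximization with applications to streaming and robustness. J. ACM, 2023.
- [FNW78] M. Fisher, G. Nemhauser, L. Wolsey. An analysis of approximations for maximizing submodular set functions II. Math. Program. Study, 1978.
- [FPT26] A $(1-1/e-\varepsilon)$ FPT approximation for submodular maximization over matroid intersections, and applications. arXiv:2612.42921.
- [HMM26] M. Hajiaghayi, D. Mittal, M. Monemizadeh. Near-optimal streaming submodular maximization over matroids. arXiv:2612.11684.
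- [HMY26] M. Hajiaghayi, M. Monemizadeh, X. Yang. The complexity of submodular matching in one-pass streams. arXiv:2611.35129.
- [HSS06] E. Hazan, S. Safra, O. Schwartz. On the complexity of approximating k-set packing. Comput. Complexity, 2006.
- [HTW20] C.-C. Huang, T. Thiery, J. Ward. Improved multi-pass streaming algorithms for submodular maximization with matroid constraints. APPROX 2020. arXiv:2102.09679.
- [LLV20] W. Li, P. Liu, J. Vondrák. A polynomial lower bound on adaptive complexity of submodular maximization. STOC 2020. arXiv:2002.09130.
- [LST25] E. Lee, O. Svensson, T. Thiery. Asymptotically optimal hardness for k-set packing and k-matroid intersection. STOC 2025.
- [LSV10] J. Lee, M. Sviridenko, J. Vondrák. Submodular maximization over multiple matroids via generalized exchange properties. Math. Oper. Res., 2010.
- [LW21] R. Levin, D. Wajc. Streaming submodular matching meets the primal-dual method. SODA 2021.
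- [MSS18] A. Marcus, D. Spielman, N. Srivastava. Interlacing families IV: bipartite Ramanujan graphs of all sizes. SIAM J. Comput., 2018.
- [NW78] G. Nemhauser, L. Wolsey. Best algorithms for approximating the maximum of a submodular set function. Math. Oper. Res., 1978.
- [Von13] J. Vondrák. Symmetry and approximability of submodular maximization problems. SIAM J. Comput., 2013.
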